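\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\langle r\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Isotopy types of expanders]{On the isotopy types of self expanders of the mean curvature flow in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which properly embedded hypersurfaces of $\R^{n+1}$ are isotopic to self expanders, for every $n\ge2$ and with no restriction on the topology. They are those which can be positioned so that the distance to the origin has no local maxima. The same criterion classifies asymptotically conical expanders in any codimension, provided the normal bundle is the sum of a line bundle and a trivial bundle. For example, uncountably many exotic $\R^4$'s are expanders in $\R^5$, and a knot is ribbon exactly when it is the link of an expanding disc in $\R^4$.
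\end{abstract}
\maketitle

\section{Introduction}

A submanifold $\Sigma^n\subset\R^N$ is a \textbf{self expander} if $\sqrt t\,\Sigma$, $t>0$, moves by mean curvature, or equivalently if $H=x^\perp/2$. There are two reasons to ask what shapes expanders can have:
\begin{itemize}
\item They describe how a flow can leave a \textbf{conical singularity}, so they record the topology which may be created there.
\item They are the \textbf{minimal submanifolds} of the nonpositively curved metric $e^{|x|^2/2n}\delta_{ij}$, so one may expect them to be as plentiful as minimal submanifolds of hyperbolic space.
\end{itemize}

In $\mathbb H^3$, de Oliveira and Soret \cite{dOS} found knotted minimal surfaces, and Mart\'in and White \cite{MW} realized every open orientable surface by a bridge principle at infinity. For expanders in $\R^3$, positive genus was obtained by Shao and Zou \cite{SZ} and by Hoffman, Mart\'in and White \cite{HMW}. Mramor and Wang \cite{MrW} then produced knotted examples. Following Meeks \cite{Meeks}, they also proved unknottedness in simple cases, starting from the observation that the distance from a point near the origin has no local maxima on an expander. Less is known in higher dimensions. Besides entire graphs \cite{EH1} and symmetric examples, there are Ding's expanders in mean convex cones \cite{Ding}, whose links can be varied by Lawson--Michelsohn surgery \cite{LM}. In the opposite direction there is the topological uniqueness theorem of Bernstein and Wang for small entropy \cite{BW}.

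We show that the absence of local maxima is the only restriction, in every dimension. Call a properly embedded submanifold of $\R^N$ \textbf{radially open} if it is ambiently isotopic to one on which $|x|^2$ is a Morse function without local maxima. Throughout, $n\ge2$.

\begin{thm}\label{main1}
A properly embedded hypersurface of $\R^{n+1}$, of finite or infinite topology, is isotopic to a self expander if and only if it is radially open. The expander can be taken to be stable.
\end{thm}

For flows out of cones one wants asymptotically conical expanders, and here we can also allow higher codimension. The \textbf{truncation} of such an expander is its intersection with a large ball, rescaled to the unit ball $B^N$. A compact submanifold $X\subset B^N$ is \emph{neat} if it meets the sphere transversally and exactly along $\partial X$. We define radial openness for such $X$ as above, using isotopies through neat submanifolds.

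\begin{thm}\label{main2}
Let $X^n\subset B^N$, $N>n$, be a compact neat submanifold whose normal bundle has $N-n-1$ pointwise independent sections. Then $X$ is isotopic to the truncation of an embedded, asymptotically conical self expander if and only if it is radially open. The expander can be taken to be strictly stable.
\end{thm}

The hypothesis on the normal bundle holds for all hypersurfaces, for all orientable submanifolds of codimension two, for all framed submanifolds, and for all surfaces without closed components in any codimension. Here are some consequences.

\begin{cor}\label{maincor}
\begin{enumerate}
\item Every connected open set $W\subsetneq S^n$ is diffeomorphic to a properly embedded stable expander in $\R^{n+1}$. In particular the Whitehead manifold is an expander in $\R^4$, and uncountably many exotic $\R^4$'s are expanders in $\R^5$.
\item The interior of every compact, connected, stably parallelizable $n$-manifold with nonempty boundary is diffeomorphic to an embedded asymptotically conical expander in $\R^{2n+1}$. In particular exotic spheres occur as links of smooth expanders.
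\item A knot type in $S^3$ is ribbon if and only if it is the type of the link of an embedded asymptotically conical expander in $\R^4$ diffeomorphic to $\R^2$.
\end{enumerate}
\end{cor}

Part (3) is the counterpart of Hass's characterization of ribbon knots by minimal discs in the $4$-ball \cite{Hass}.

To prove the theorems we show that any handle of index at most $n-1$ can be attached to a strictly stable expander at infinity. The closest precedent is the bridge principle of \cite{MW}, which attaches $1$-handles to surfaces in $\mathbb H^3$; see also \cite{Smale,WhiteBridge} for compact bridges. That argument uses the dilations of hyperbolic space, which have no counterpart here. In high dimensions one must also rule out singularities.

We first push thin fingers out of the link until the handle is small and round, in the spirit of holonomic approximation \cite{EM}. We then insert a symmetric model handle. The models degenerate as their width tends to zero, but only at a polynomial rate, whereas two expanders whose links agree locally agree there to infinite order. This is what allows them to be glued. Higher codimension is reduced to immersed hypersurfaces by the compression theorem of Rourke and Sanderson \cite{RS}.

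\section{Construction of expanding fingers and handles as models}

Write $r=|x|$, $\theta=x/r$ and $\rr=(1+r^2)^{1/2}$, and let $C(G)$ be the cone over a subset $G$ of the sphere. On a submanifold put
\[
\EE=H-\tfrac12x^\perp,\qquad \LL=\Delta+\tfrac12x\cdot\nabla,\qquad L=\LL+|A|^2-\tfrac12 .
\]
For a function $\varphi$ on the ambient space, with $T$ the tangent plane,
\begin{equation}\label{ambient}
\LL\varphi=\tr_T\nabla^2\varphi+(\tfrac12x+\EE)\cdot\nabla\varphi .
\end{equation}
In particular $\LL r^2=2n+r^2$ on an expander. On an expanding hypersurface, $L$ is the Jacobi operator.

An expander is \emph{strictly stable} if it carries a smooth function $h>0$ with $Lh<0$. A properly immersed submanifold is \emph{asymptotically conical} with \emph{link} $\Gamma$, a closed immersed submanifold of the sphere, if outside a compact set it is a normal graph over $C(\Gamma)$ of a section $u$ with $|u|+r|\nabla u|+r^2|\nabla^2u|=o(r)$.

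In this section we study expanders whose link has a thin addition of width $w$. The plan is as follows:
\begin{enumerate}
\item Show that the addition is invisible except in a shell whose radii are powers of $1/w$.
\item For two kinds of additions, fingers and round handles, bound the curvature and the stability in this shell by powers of $1/w$.
\end{enumerate}

A \emph{minimizer} is a set $E\subset\R^{n+1}$ which minimizes $\int_{\partial E}e^{r^2/4}$ under compact perturbations. We take $E$ closed, and write $M=\partial E$ and $E_t=\sqrt t\,E$. We say that $E$ has \emph{link} $\Omega$, a compact smooth domain in $S^n$, if $E$ and its complement lie within bounded distance of $C(\Omega)$ and its complement. We then put $E_0=C(\Omega)$. Such an $E$ is obtained by minimizing in $B_R$ with boundary data $C(\Omega)$ and letting $R\to\infty$ \cite{Ilm,Ding}. We use the following standard facts.

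\smallskip
\noindent\textbf{(M1)} At the scale $1/\rr$ the weight is uniformly controlled. So compactness, the volume density estimates and De Giorgi's regularity theorem hold at that scale with uniform constants \cite{Giusti,Simon}. In particular, suppose $E$ and its complement lie on opposite sides of a hypersurface with $|A|\le1$, up to an error much smaller than $1/r$. Then $M$ is a smooth graph over it. Also, where $|A|\le\Lambda$ with $\Lambda\ge\rr$, balls of radius $c/\Lambda$ meet $M$ in a single graph.

\smallskip
\noindent\textbf{(M2)} Suppose a smooth function $f(x,t)$, restricted to the track of $E_t$ up to a given time, has a local maximum at that time at a point where $\nabla f\ne0$. Then $(\partial_t-\tr_T\nabla^2)f\ge0$ there, where $T=(\nabla f)^\perp$. This follows from the maximum principle for stationary varifolds \cite{WhiteMax} and self-similarity. The same holds for the closure of the complement. Both flows therefore avoid compact smooth flows, such as shrinking spheres.

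\smallskip
\noindent\textbf{(M3)} Every component of the regular part of $M$ is unbounded. If $E,E'$ are minimizers and $E\setminus E'$ is bounded, then $E\subset E'$. Indeed $E\cap E'$ is a minimizer which equals $E$ outside a ball, and unique continuation applies. Entire graphical expanders bound minimizers \cite[Lemma 3.1]{Ding}.

\smallskip
For a submanifold $\Gamma$ of a sphere, write the mean curvature flow starting from $C(\Gamma)$ as a normal graph and take its Taylor polynomial of degree $J$ in $t$. This gives the \emph{formal expander}
\[
\Gamma[J]=\Big\{r\theta+\sum_{j=1}^Jr^{1-2j}u_j(\theta):\theta\in\Gamma,\ r\text{ large}\Big\}.
\]
The normal fields $u_j$ depend locally on $\Gamma$, and $\EE=O(r^{-1-2J})$ with corresponding bounds on derivatives.

We say that $\Gamma$ has \emph{bounded geometry at scale $\delta$} if, after dilation by $1/\delta$, it meets small balls in single graphs with bounds on all derivatives. Constants may depend on these bounds and on $J$. For $t\le c\delta^2$, and near the unit sphere, $\sqrt t\,\Gamma[J]$ then has bounded geometry at scale $\delta$ and moves by mean curvature up to an error $C\delta^{-1}(t/\delta^2)^J$.

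\begin{lem}\label{barrier}
Let $\Gamma$ be a hypersurface of $S^n$ with bounded geometry at scale $\delta$ in $B_{4\delta}(\theta_0)$, and let $d_t$ be a signed distance to $\sqrt t\,\Gamma[J]$, $J\ge2$. Let $E_t$ satisfy \textup{(M2)}. If $t_1\ge0$ and $d_{t_1}\le\eps\le c\delta$ on $E_{t_1}\cap B_{3\delta}(\theta_0)$, then
\[
d_t\le e^{Ct/\delta^2}\eps+C\delta(t/\delta^2)^J\quad\text{on }E_t\cap B_\delta(\theta_0),\qquad t_1\le t\le c\delta^2 .
\]
\end{lem}

\begin{proof}
Rescale so that $\delta=1$, and assume $\eps>0$. Shrinking spheres give $d_t\le\eps+C\sqrt t$ on $E_t\cap B_2$. Take a smooth $0\le\psi\le1$ which vanishes on $B_1$ and equals $1$ outside $B_2$; then $|\nabla\psi|^2\le C\psi$. Put
\[
\varphi=\eps e^{\Lambda t}+\kappa(\psi+\Lambda t)^J .
\]
We choose $\kappa$ small, then $\Lambda$ large, then $c$ small. Thus $\Lambda t\le1$, $|\nabla\varphi|\le\frac12$, and $d_t<\varphi$ on $E_t\cap\partial B_2$.

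Suppose $d_t-\varphi$ first vanishes at an interior point. There $d_t$ is small and positive, hence smooth, and $(\partial_t-\Delta)d_t\le Cd_t+Ct^J$. The unit normal $\nu$ of $T=(\nabla d_t-\nabla\varphi)^\perp$ satisfies $|\nabla^2d_t(\nu,\nu)|\le C|\nabla\varphi|^2$, because $\nabla^2d_t$ annihilates $\nabla d_t$. So (M2) gives
\[
\partial_t\varphi\le C\big(\varphi+t^J+|\nabla\varphi|^2+|\nabla^2\varphi|\big)
\le C\eps e^{\Lambda t}+C\kappa(\psi+\Lambda t)^{J-1}+Ct^J .
\]
This is false for large $\Lambda$.
\end{proof}

Apply the lemma with $\eps=t_1=0$ to both sides of an expander, and use (M1) and interior estimates at the scale $1/r$. We obtain:

\begin{cor}\label{expansion}
Let $M$ be the boundary of a minimizer, or a sheet of an end of an asymptotically conical expanding hypersurface. Suppose its link $\Gamma$ has bounded geometry at scale $\delta$ in $B_{4\delta}(\theta_0)$, and let $J\ge4$. Then in $C(B_{\delta/2}(\theta_0))\cap\{r\ge C\delta^{-2}\}$, $M$ is the normal graph over $\Gamma[J]$ of a function $u$ with $|\nabla^iu|\le C_ir^{1+i-J}$.
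\end{cor}

Now let $\Omega^0\subset S^n$ be a smooth domain, possibly empty, and let $K^*$ be a compact subset of a smooth hypersurface $P\subset S^n$. A \textbf{thin family} is a sequence of minimizers $E_w$, $w\to0$, whose links $\Omega_w$ have boundaries of bounded geometry at scale $w^2$ and satisfy
\[
\Omega^0\subset\Omega_w\subset\Omega^0\cup\{\operatorname{dist}(\cdot,K^*)\le Cw\}.
\]
We put $M_w=\partial E_w$ and $\ell=w^{-1/100}$.

\begin{lem}\label{invisible}
For a thin family and $J\ge4$ there is $R_J$ such that, for small $w$, $M_w\cap\{R_J\le r\le\ell\}$ is the normal graph over $(\partial\Omega^0)[J]$ of a function with
\[
|\nabla^iu|\le C_ir^i\big(w^{1/8}r+r^{1-J}\big).
\]
\end{lem}

\begin{proof}
Put $\delta=w^{1/8}$ and $t_1=w^{1/2}$, and let $\theta_0$ be at distance at least $5\delta$ from $\Omega^0$. We claim that $\theta_0\notin E_t$ for $t_1/4\le t\le4t_1$.

If $\Omega_w$ misses $B_{4\delta}(\theta_0)$, this follows from shrinking spheres. Otherwise apply Lemma \ref{barrier}, starting at time $0$, with $\eps=Cw$, $J=4$ and both signed distances to $P$. It shows that $(E_w)_t\cap B_\delta(\theta_0)$ lies within $Cw$ of $\sqrt t\,P[4]$. So near $r\theta_0$, where $r=t^{-1/2}\approx w^{-1/4}$, the set $E_w$ lies within $Cwr\le Cw^{1/2}/r$ of a smooth hypersurface. By the density estimate it does not contain $r\theta_0$. This proves the claim.

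Hence at time $t_1$, in the shell $\frac12\le r\le2$, the flow lies within $C\delta$ of $C(\Omega^0)$. Apply Lemma \ref{barrier} to it again, starting at time $t_1$, at a fixed scale and with $\Gamma=\partial\Omega^0$. Apply the lemma also to the complement, starting at time $0$. For $R_J\le r\le2\ell$, we find that $E_w$ and its complement lie on opposite sides of $(\partial\Omega^0)[J]$ up to an error $C(w^{1/8}r+r^{1-2J})$. Since $w^{1/8}r\le Cr^{-11}$, we can use (M1).
\end{proof}

Corollary \ref{expansion} also applies for $r\ge w^{-5}$, and it applies at a fixed scale away from $K^*$. So for any fixed neighborhood $U^*$ of $K^*$ there is $R_0$ with the following property. On $\{r\ge R_0\}$, $M_w$ is smooth, with $|A|\le\frac1{10}$ and $|x^T|\ge\frac r2$, outside the \textbf{exceptional region}
\[
C(U^*)\cap\{\ell\le r\le w^{-5}\}.
\]
We call a thin family a \textbf{model family} if there is $p\ge1$ such that $M_w\cap\{R_0\le r\le w^{-10}\}$ is smooth and carries a smooth function $h$ with
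\begin{equation}\label{model}
|A|\le w^{-p},\qquad 1\le h\le w^{-p},\qquad|\nabla h|\le w^{-p},\qquad Lh\le-1 .
\end{equation}

Our first models are \emph{fingers}. Write $x=(x',z)\in\R^n\times\R$, let $\ee$ be the vertical unit vector, and use the coordinates $\vartheta=x'/|x'|$, $\zeta=z/|x'|$ on $S^n\setminus\{\pm\ee\}$. Let $f$ and $a\ge0$ be smooth functions on $S^{n-1}$, and let $Z$ be a compact subset of a hypersurface of $S^{n-1}$. Let $0\le\chi_w\le1$ equal $1$ near $Z$, vanish at distance $w$ from $Z$, and satisfy $|\nabla^i\chi_w|\le C_iw^{-i}$. Put
\[
\Omega^0=\{\zeta\le f\},\qquad\Omega_w=\{\zeta\le f+a\chi_w\},\qquad K^*=\{\vartheta\in Z,\ f\le\zeta\le f+a\}.
\]

\begin{prop}\label{finger}
There is a model family with these links in which each $M_w$ is an entire graph over $\R^n$.
\end{prop}

\begin{proof}
The cone over $\partial\Omega_w$ is a graph with Lipschitz constant at most $C/w$. By \cite{EH1,Stavrou} it evolves as a smooth graphical expander with the same Lipschitz bound, and this bounds a minimizer. The upward unit normal satisfies $\nu_z\ge cw$. The Ecker--Huisken estimate $|A|^2\le C(n)\sup\nu_z^{-4}$ \cite[\S3]{EH2} bounds the curvature. Since $L\nu_z=-\nu_z/2$, we can take $h=Cw^{-1}\nu_z$.
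\end{proof}

Our second models are \emph{round handles}. Let $0\le k\le n-1$ and $m=n-k$, and write $x=(s,y,z)\in\R^k\times\R^m\times\R$. By the \emph{axis} we mean $\{s=0,\ y=0\}$. Let $Q\subset\R^2$ be the region $\{\sigma\ge0\}\cup\{\eta\le1\}$ with its corner filled in smoothly, in such a way that $Q$ is preserved by increasing $\sigma$ and by decreasing $\eta$. For $0<\lambda\le\frac12$ put
\[
\Omega_{\lambda,w}=\big\{\theta\in S^n:(|s|-\lambda,\ |y|+w^2\lambda)\in wQ\big\}.
\]
This is $\Omega^0=\{|s|\ge\lambda\}$ together with tubes of radius about $w$ around the two antipodal caps $K^*=\{y=0,\ |s|\le\lambda\}$. Let $K$ be the cap with $z>0$.

\begin{rem}[Ansatz]
If $m\ge2$, the tube pinches at time $w^2/(2(m-1))$. If $m=1$ it is a slab, which does not pinch under the smooth flow. However, near a distant point an expander resembles a translator of speed $r/2$, and a grim reaper of this speed fits across the slab when $r^2w=\pi$. So we expect the critical point of the handle at the radius
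\[
\rho=\sqrt{\pi/w}\quad(m=1),\qquad\qquad\rho=\sqrt{2(m-1)}\,/w\quad(m\ge2).
\]
We will use the parameter $\lambda$ to avoid singular and degenerate minimizers.
\end{rem}

\begin{prop}\label{handle}
Given $0<\lambda_0\le\frac12$, there are $\lambda\in[\lambda_0/2,\lambda_0]$ and a model family with links $\Omega_{\lambda,w}$ which has the following properties in $\{z>0,\ r\ge R_0\}$.
\begin{enumerate}
\item The function $r$ has exactly one critical point on $M_w$. It lies on the axis and is nondegenerate of index $k$.
\item On each sphere below the critical radius, $E_w\cap\{y=0\}$ has the form $\{|s|\ge\sigma(r)\}$ with $\sigma$ smooth. Along the boundary of this set, $M_w$ is tangent to the $y$-directions.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small $w$. For each $\lambda$ let $E_\lambda$ be a subsequential limit, as $R\to\infty$, of the largest minimizers in $B_R$ with boundary data $C(\Omega_{\lambda,w})$. These sets are invariant under $O(k)\times O(m)$ and under $z\mapsto-z$. Lemma \ref{invisible} and all the estimates below are uniform in $\lambda$.

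Let $\lambda'<\lambda$, and let $\mathcal R$ be a rotation which moves points of $S^n$ by at most $\alpha$. By (M3) and the form of $Q$,
\begin{equation}\label{nested}
\mathcal RE_\lambda\subset E_{\lambda'}\quad\text{if }\alpha\le\tfrac12w^2(\lambda-\lambda'),\ \text{ or if }\mathcal R\text{ fixes }y\text{ and }\alpha\le\tfrac12(\lambda-\lambda').
\end{equation}
We often write $E$, $M$ for $E_\lambda$, $\partial E_\lambda$, and $\nu$ for the outward normal.

\smallskip
\emph{Step 1: monotonicity.} Put $X_s=z\partial_{s_1}-s_1\partial_z$ and $X_y=z\partial_{y_1}-y_1\partial_z$. We claim that the flow of $X_s$ in $\{z>0,\ s_1>0\}$, and the flow of $-X_y$ in $\{z>0,\ y_1>0\}$, carry points of $E$ into $E$.

The link has these properties, and we transfer them by polarization. Let $\tau$ be the polar angle in the plane of the rotation, so that the quadrant in question is $0<\tau<\pi/2$ and the flow increases $\tau$. Let $F$ be the largest minimizer in $B_R$. Let $F'$ be its reflection under $\tau\mapsto2\alpha-\tau$, where $0<\alpha<\pi/2$. Let $W=\{\alpha<\tau<\alpha+\pi/2\bmod\pi\}$, and let $F^*$ equal $F\cup F'$ in $W$ and $F\cap F'$ outside $W$.

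Outside $B_R$ we have $F^*=F$. Since $F$ is invariant under $\tau\mapsto\tau+\pi$, for almost every $\alpha$ the sets $F$ and $F'$ have a common trace on $\partial W$. The reflection exchanges $W$ and its complement, so by submodularity of perimeter $F^*$ is also a minimizer. Hence $F^*\subset F$, that is, $F'\cap W\subset F$. This gives the claim.

Thus the Jacobi fields $\langle X_s,\nu\rangle$ and $\langle X_y,\nu\rangle$ have signs in these quadrants. Neither vanishes on an open set. Otherwise it would vanish on an unbounded component of the regular part of $M$, and so on a component of $\partial\Omega_{\lambda,w}$. But each such component contains a piece of tube and, if $k\ge1$, a piece of $\{|s|=\lambda\}$. By the strong maximum principle, at regular points with $z>0$,
\begin{equation}\label{signs}
\langle X_s,\nu\rangle<0\ \text{ if }s_1>0,\qquad\qquad\langle X_y,\nu\rangle>0\ \text{ if }y_1>0 .
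\end{equation}

\smallskip
\emph{Step 2: where $M$ can approach the axis.} Fix $\eps>0$. We claim that for small $w$ the ball $B_{1/z}(z\ee)$ misses $E$ if $\ell/2\le z\le(1-\eps)\rho$, and lies in $E$ if $z\ge(1+\eps)\rho$.

Suppose $m\ge2$. Dilate the flow parabolically by $1/w$ about points of $C(K)$ near $\ee$. The initial sets converge to a solid cylinder. By (M2) the flows converge, in the Hausdorff sense, to the shrinking cylinder and its complement. So for $t\le((1+\eps)\rho)^{-2}$ the set $E_t$ contains a ball of radius $c(\eps)w$ about $\ee$, which gives the second assertion. At time $((1-\eps)\rho)^{-2}$, $E_t$ misses a ball $B_\delta(\ee)$ with $\delta=\delta(\eps)$. This follows near $C(K)$ from the convergence, and elsewhere from shrinking spheres. One more shrinking sphere then gives the first assertion.

Suppose $m=1$. Consider the expanding curve in the $(y,z)$-plane whose closest point to the origin is $r_0\ee$. Its angle $\alpha$ with the radial direction satisfies Clairaut's relation $re^{r^2/4}\sin\alpha=r_0e^{r_0^2/4}$. So its polar angle $\phi(r)=\int_{r_0}^r\tan\alpha\,dr/r$ satisfies
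\[
r_0^2\,\phi(r)=2\arccos e^{-(r^2-r_0^2)/4}+o(1)\qquad\text{uniformly as }r_0\to\infty .
\]
Choose $r_0=(1+o(1))\rho$ so that $\phi(\infty)=w-w^2$. The product with $\R^k$ of the region above this curve lies in $E$, by (M3). At heights $z\ge(1+\eps)\rho$ its half-width is $(1-o(1))wz>3/z$. This gives the second assertion.

For the first, work in the cone $\{z>0,\ |s|\le\lambda r/2\}$. Lemma \ref{barrier}, applied to $\{y=0\}$ at a small fixed scale, gives
\[
|y|\le(1+\eps/10)\,wr+Cr^{-7}\qquad\text{on }E\cap\{r\ge\ell/4\}.
\]
By the density estimate, $E$ has no points in this cone with $\ell/3\le r\le c\rho$. On $E\cap\{c\rho\le r\le(1-\eps/2)\rho\}$ the function $\mathsf y=ry/2$ satisfies $|\mathsf y|\le(1-\eps/2)\pi/2$. Fix $\kappa>1$ with $\kappa(1-\eps/2)<1$, and on this compact set consider
\[
\Phi=\frac{r^2}4+\frac1\kappa\log\cos(\kappa\mathsf y)+\rho^2\psi(|s|/r).
\]
Here $\psi\ge0$ is smooth, vanishes near $0$, and has $\psi(\lambda/2)=1$.

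If the assertion fails, then $\min\Phi\le((1-\eps)\rho+1)^2/4$. So the minimum is not attained on the boundary of the region. We compute
\begin{gather*}
\nabla\Phi=\tfrac r2\big(\theta-\tan(\kappa\mathsf y)\,\partial_y+\xi+o(1)\big),\qquad\tfrac12x\cdot\nabla\Phi=\tfrac{r^2}4+O(1),\\
\nabla^2\Phi=-\kappa\sec^2(\kappa\mathsf y)\,\nabla\mathsf y\otimes\nabla\mathsf y+O(1).
\end{gather*}
The vector $\xi$ is bounded, and $\theta$, $\partial_y$, $\xi$ are orthogonal up to $o(1)$. So the projection of $\nabla\mathsf y$ to $T=(\nabla\Phi)^\perp$ has squared length at least $\frac{r^2}4(\cos^2(\kappa\mathsf y)-o(1))$. Hence
\[
\tr_T\nabla^2\Phi+\tfrac12x\cdot\nabla\Phi\le(1-\kappa+o(1))\tfrac{r^2}4<0,
\]
which is impossible at a minimum on $E$. The claim is proved.

From now on we let $\eps=\eps(w)\to0$ so slowly that the claim still holds and $\eps\rho^2\to\infty$. We call the segment $|z-\rho|\le\eps\rho$ of the axis the \emph{window}.

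\smallskip
\emph{Step 3: curvature.} We use two facts about area-minimizing cones. First, a cone which is carried into itself by translation in some direction is a half-space or is invariant in that direction \cite[Chapter 15]{Giusti}. Second, an $O(j)$-invariant one in $\R^j\times\R$ is a half-space.

Let $d$ be the minimum of $1/r$ and the distance to the axis. We claim that in the exceptional region $M$ is regular off the axis, with $|A|\le C/d$. It suffices to show that any limit of dilations by $1/d$ about such points has a half-space as its tangent cone at the origin. At least one of $|s|/d$ and $|y|/d$ stays away from zero along the sequence.

If $|s|/d$ stays away from zero, the cone is invariant in the $k-1$ directions of the $O(k)$-orbit. By Step 1 it is also monotone in the direction of $X_s$. If $|s|/d\to0$, the cone is $O(k)$-invariant. The same alternative holds for $y$. So a singular cone would split off all these directions, leaving a cone in $\R$, or a rotationally invariant cone in $\R^m\times\R$ or $\R^k\times\R$. There is no such singular cone, and the claim follows.

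It remains to treat the window. Let $D=\{|s|,|y|\le10/\rho,\ |z-\rho|\le2\eps\rho\}$. The function $F(\lambda)=\rho^{n+1}|E_\lambda\cap D|$ is nonincreasing and at most $C\eps\rho^2$. Hence
\[
\int\big(F(\lambda-2\rho^{-2})-F(\lambda+2\rho^{-2})\big)\,d\lambda\le C\eps .
\]
Discard the $\lambda$ for which the integrand exceeds $\sqrt\eps$; they have measure at most $C\sqrt\eps$. For the remaining $\lambda$, \eqref{nested} gives
\[
\rho^{n+1}\,|(\mathcal RE\,\triangle\,E)\cap D|\le\sqrt\eps
\]
for every rotation $\mathcal R$ of the $(s,z)$-variables through an angle at most $\rho^{-2}$.

Dilate by $\rho$ about points of the window and let $w\to0$. These rotations converge to translations in $s$. So in the ball of radius $5$ each limit is the product of $\R^k$ with an $O(m)$-invariant weighted minimizer in $\R^m\times\R$. This limit is smooth, so the convergence is smooth. Together with Step 2, this shows that $M$ is smooth with $|A|\le Cr$ throughout the exceptional region.

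\smallskip
\emph{Step 4: critical points.} At a critical point of $r$ the normal is radial, so all rotational Jacobi fields vanish. By \eqref{signs} the point lies on the axis. Conversely, at a point $z_0\ee\in M$ with $z_0\ge R_0$, the symmetry gives the expansions
\[
z=z_0+\tfrac a2|s|^2+\tfrac b2|y|^2+\cdots,\qquad r^2=z_0^2+(1+az_0)|s|^2+(1+bz_0)|y|^2+\cdots .
\]
The expander equation reads $ka+mb=z_0/2$. The point is in the window, so Step 3 gives $a=o(\rho)$, and hence $b>0$.

By \eqref{signs} for $X_y$, $E$ therefore lies above $M$ at this point. So the axis enters $E$ at every crossing, and by Step 2 there is exactly one crossing. For $k\ge1$, the Hopf lemma applied to $\langle X_s,\nu\rangle$ gives $1+az_0<0$. This proves (1). Part (2) follows from \eqref{signs} and the $O(m)$ symmetry.

\smallskip
\emph{Step 5: the supersolution.} The volume of $E_\lambda\cap B_{3w^{-10}}$ is a monotone function of $\lambda$. Outside a set of $\lambda$ of measure $Cw$ it is differentiable, with derivative bounded by a fixed power of $1/w$. Take such a $\lambda$, not discarded in Step 3, and let $\lambda'\uparrow\lambda$.

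Then $\partial E_{\lambda'}$ converges smoothly to $M$ on a neighborhood of $\{R_0\le r\le w^{-10}\}$, as the graph of a function $u\ge0$. The volume bound controls $\int u/(\lambda-\lambda')$. By Harnack's inequality on balls of radius $c/r$, a subsequence of $u/(\lambda-\lambda')$ converges to a solution $h_0\ge0$ of $Lh_0=0$. Both $h_0$ and $|\nabla h_0|$ are bounded by a fixed power of $1/w$.

The first case of \eqref{nested}, applied to rotations in the plane of $x$ and $\nu$, gives $h_0\ge cw^2|x^T|$. So $h_0\ge cw^2\rr$ on the two boundary spheres. Since $(\LL-\frac12)h_0\le0\le(\LL-\frac12)\rr$, the same bound holds between them. Finally, $Lr^2\ge2n$. Thus $h=w^{-23}h_0-r^2$ satisfies \eqref{model} for some $p$.

The measure of the discarded parameters tends to zero with $w$. So along a suitable sequence $w\to0$, a single $\lambda\in[\lambda_0/2,\lambda_0]$ is never discarded.
\end{proof}

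\section{Grafting the models onto a given expander}

We begin with a perturbation lemma in any codimension. When a function is locally the minimum of finitely many smooth functions, a differential inequality for it means that each function attaining the minimum satisfies the inequality there.

\begin{lem}\label{perturb}
Let $Y^n\to\R^N$ be asymptotically conical, and let $p,\gamma\ge1$. Let $\omega(r)>0$ satisfy $|\omega'|\le C_0\omega$ and $\omega\le C_0\rr^{-\gamma-3p}$. Suppose that $|\nabla^iA|\le C_0\rr^{(i+1)p}$ for $i\le3$, and that there is a function $B$ on $Y$ with
\[
0<B\le C_0\omega,\qquad LB\le-\omega\rr^{-\gamma}.
\]
There are $\eps_0$ and $C$, depending only on $N,p,\gamma,C_0$, with the following property. If
\[
|\EE|+|\nabla\EE|\le\eps\,\omega\rr^{-\gamma},\qquad\eps\le\eps_0,
\]
then there is a normal section $u$, with $|\nabla^iu|\le C\eps\,\omega\rr^{ip}$ for $i\le2$, whose graph is a strictly stable asymptotically conical expander with the same link.
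\end{lem}

\begin{proof}
Project the error of the graph of $u$ to the normal bundle of $Y$. The expander equation becomes $\EE+\mathbf Lu+\mathbf Q(u)=0$, where
\[
\mathbf Lu=\Delta^\perp u+\tfrac12\nabla^\perp_{x^T}u+\langle A_{ij},u\rangle A_{ij}-\tfrac12u .
\]
Kato's inequality gives $L|u|\ge-|\mathbf Lu|$ wherever $u\ne0$. We use scale-invariant H\"older norms on intrinsic balls of radius $\mu=c\rr^{-p}$.

Suppose $\|f\|_{0,\alpha}\le\omega\rr^{-\gamma}$. On any compact domain, a solution of $\mathbf Lu=f$ with zero boundary values satisfies $|u|\le B$, by the maximum principle. So the Dirichlet problems are solvable. By the Schauder estimates, they converge along an exhaustion to a solution with $\|u\|_{2,\alpha}\le C\omega$. This solution is unique among sections tending to zero. Indeed $|A|\to0$ at infinity, so $L(B+\delta)<0$ for small $\delta>0$.

On sections which are small compared with $\mu$,
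\[
\|\mathbf Q(u)-\mathbf Q(u')\|_{0,\alpha}\le C\mu^{-3}\big(\|u\|_{2,\alpha}+\|u'\|_{2,\alpha}\big)\|u-u'\|_{2,\alpha}.
\]
Since $\mu^{-3}\omega\le C\rr^{-\gamma}$, the map $u\mapsto-\mathbf L^{-1}(\EE+\mathbf Q(u))$ is a contraction of the ball $\{\|u\|_{2,\alpha}\le C\eps\omega\}$. The decay of its fixed point shows that the graph is asymptotically conical with the same link.

Finally, solve $Lh=-\omega\rr^{-\gamma}$ in the same way. Then $h>0$ and $\|h\|_{2,\alpha}\le C\omega$. The operator $L'$ of the graph satisfies $|(L'-L)h|\le C\eps\mu^{-3}\omega^2$, so $L'h<0$. Replacing $h$ by a close smooth approximation finishes the proof.
\end{proof}

Let $\Sigma$ be strictly stable and asymptotically conical, with $Lh<0$. For small $\delta>0$ we also have $L(h+\delta)<0$. Moreover $Lr^{-\beta}\le-r^{-\beta}/4$ for large $r$. Taking the minimum of these two functions, we obtain for each $\beta>0$ a function $B_\beta>0$ on $\Sigma$ with
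\begin{equation}\label{oldbarrier}
LB_\beta\le-c\rr^{-\beta},\qquad B_\beta=\Lambda r^{-\beta}\ \text{ outside a compact set}.
\end{equation}

To reach codimension $q+1$ we work with immersed hypersurfaces of $\R^{n+1}$, and record the other $q$ coordinates as heights. A \textbf{sheet} is an $n$-manifold $\NN$ with an embedding $(\iota,v):\NN\to S^n\times\R^q$ such that $\iota$ is a local diffeomorphism. For Theorem \ref{main1} one takes $q=0$. A sheet is then an open subset of $S^n$, and the heights can be ignored.

The cone over $\NN$ is locally isometric to $\R^{n+1}$, and it carries the function $V=|x|\,v$. Suppose the link of an immersed expander $\Sigma$ is a closed embedded hypersurface of $\NN$. Then the part of $\Sigma$ outside some ball $B_{R_1}$ lifts to an embedded hypersurface of this cone. We cut off $V$ so that it vanishes for $r\le R_1$.

By \eqref{ambient} and homogeneity, $|(\LL-\frac12)V|\le C/\rr$. On every expander one also has
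\[
(\LL-\tfrac12)(r^2+12)^{-1/2}\le-\tfrac14(r^2+12)^{-1/2},\qquad(\LL-\tfrac12)(r^2+2n)^{1/2}\le0 .
\]
So there is a unique $v_\Sigma:\Sigma\to\R^q$ with $\LL v_\Sigma=v_\Sigma/2$ and $v_\Sigma-V=o(r)$, and it satisfies
\begin{equation}\label{height}
|v_\Sigma-V|\le C/\rr .
\end{equation}
Here $C$ depends only on $R_1$ and on a compact subset of $\NN$ over which the lift lies. We call $\Sigma$ \textbf{admissible} if it is strictly stable and $\hat\Sigma=(x,v_\Sigma)$ is an embedding into $\R^{n+1+q}$.

\begin{lem}\label{lift}
Let $\Sigma$ be admissible, and let $Y_j$ be immersed hypersurfaces converging smoothly to $\Sigma$ on compact sets. Suppose that outside $B_{R_1}$ they are embedded in the cone over a fixed compact subset of $\NN$. Let $v_j:Y_j\to\R^q$ converge locally uniformly to $v_\Sigma$, with $|v_j-V|\le C/\rr$. Then $\hat Y_j=(x,v_j)$ is an embedding for large $j$, and its isotopy class does not depend on the choice of $v_j$. If the $Y_j$ are asymptotically conical expanders, one may take $v_j=v_{Y_j}$.
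\end{lem}

\begin{proof}
Two distinct points of $Y_j$ with the same position and $r>R_1$ lie over distinct points of $\NN$ with the same image in $S^n$. So their heights differ by at least $cr-C/r$, which is positive outside a fixed ball. Inside that ball we use the convergence. The hypotheses on $v_j$ are preserved by linear interpolation, which gives the isotopy. The last statement follows from \eqref{height} and the uniqueness of $v_\Sigma$.
\end{proof}

In particular we may replace the heights by $V$ outside a large ball, and we do so whenever we speak of isotopy classes. We identify $S^n\times\R^q$ with its radial projection to $S^{n+q}$.

Now let $\Sigma$ be admissible with link $\Gamma\subset\NN$, and let $M_w$ be a model family. Let $U\subset\NN$ be an open set on which $\iota$ is injective, and identify it with its image. Assume that
\begin{equation}\label{match}
K=K^*\cap U\text{ is compact},\qquad\Gamma\cap U=\partial\Omega^0\cap U .
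\end{equation}
Choose open sets $K\subset U_1\Subset U_2\Subset U_3\Subset U_4\Subset U$. Let $\Gamma_w\subset\NN$ be obtained from $\Gamma$ by replacing $\Gamma\cap U$ with $\partial\Omega_w\cap U$.

Let $R$ be large and then $w$ small. Consider the two regions
\[
C(U_4\setminus U_3)\cap\{r\ge R\},\qquad\qquad C(U_4)\cap\{R\le r\le2R\}.
\]
In both, $\Sigma$ and $M_w$ are graphs over $\Gamma[J]$, by Corollary \ref{expansion} and Lemma \ref{invisible}. Interpolate between the two graphs with a fixed cutoff in $\theta$ and a fixed cutoff in $r/R$. This gives a hypersurface $Y$ with link $\Gamma_w$. It equals $M_w$ in $C(U_3)\cap\{r\ge2R\}$, and equals $\Sigma$ outside $C(U_4)\cap\{r\ge R\}$.

\begin{prop}\label{graft}
For $R$ large and then $w$ small, there is an admissible expander $\Sigma'$ with link $\Gamma_w$ such that $\hat\Sigma'$ is isotopic to $\hat Y$. On any given ball, $\Sigma'$ is as close as we like to $\Sigma$, and the isotopy is as close as we like to the identity.
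\end{prop}

\begin{proof}
Let $p$ be as in \eqref{model}. Put
\[
\gamma=600p,\qquad\beta=500(\gamma+300p),\qquad J=\beta+\gamma+10,
\]
and
\[
\bar\omega=(1+w^{10}r^2)^{-\beta/2},\qquad\omega=(\rr^{-\beta}+\ell^{-\beta})\,\bar\omega .
\]
The weight $\omega$ is nonincreasing, and $c\rr^{-\beta}\le\omega\le C\rr^{-\beta/500}$. In the exceptional region it is comparable to $\ell^{-\beta}$. All constants below are independent of $R$ and $w$.

In the exceptional region $w^{-1}\le r^{100}$. So interior estimates give the curvature bounds of Lemma \ref{perturb}, with exponent $100p$. The error $\EE$ is supported in the two interpolation regions, where
\[
|\EE|+|\nabla\EE|\le Cr^{5-J}+o(1)\,\mathbf 1_{\{r\le3R\}}\qquad\text{as }w\to0 .
\]
So the hypothesis on $\EE$ holds with $\eps$ arbitrarily small. It remains to construct $B$, which is a sum of three terms.

\emph{The first term.} Let $\psi(\theta)\in[0,1]$ equal $1$ on $U_1$ and be supported in $U_2$. Regard it as a function on $Y$, cut off inside a fixed ball, and put $b=\omega\rr^{-\gamma\psi}$. For large $r$ we have $x\cdot\nabla b\le0$ and $|\nabla^ib|\le C(\log r/r)^ib$. By \eqref{ambient} there is a fixed $R_2$ such that
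\[
Lb\le(|A|^2-\tfrac14)\,b\qquad\text{for }r\ge R_2 .
\]
Thus $Lb\le-b/8$ except in $B_{R_2}$ and in the exceptional region, which we may take to lie in $C(U_1)$. In $B_{R_2}$ we have $Lb\le C$. In the exceptional region, $Lb\le Cw^{-2p}\ell^{-\beta-\gamma}$.

\emph{The second term.} Let $\chi_0(r)$ cut off between $R/2$ and $R$, and consider $\Lambda_0\chi_0B_{\beta+\gamma+1}$ with $B_{\beta+\gamma+1}$ as in \eqref{oldbarrier}. For a fixed large $\Lambda_0$, it corrects the failure in $B_{R_2}$. Its cutoff error is at most $CR^{-\beta-\gamma-1}\le Cb/R$.

\emph{The third term.} On $M_w\cap\{r\ge R_0\}$, with $h$ as in \eqref{model} and $\Lambda_1=2^\beta w^{-p}$, put
\[
g=\begin{cases}h,&r\le w^{-5},\\ \min(h,\Lambda_1\bar\omega),&w^{-5}\le r\le w^{-10},\\ \Lambda_1\bar\omega,&r\ge w^{-10}.\end{cases}
\]
The definitions agree near the two transition radii. Since $|A|\le\frac1{10}$ for $r\ge w^{-5}$, we have
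\[
Lg\le-\bar\omega/4,\qquad g+|\nabla g|\le Cw^{-2p}\bar\omega .
\]
Let $\chi_1$ be a product of cutoffs in $\theta$ and $r/R$ which equals $1$ on $C(U_2)\cap\{r\ge3R\}$ and is supported in $C(U_3)\cap\{r\ge2R\}$. The third term is $\eta\chi_1g$, where $\eta=\ell^{-\beta-\gamma/2}=w^{3p}\ell^{-\beta}$.

In the exceptional region, $L(\eta g)\le-c\eta$. There $Lb$ and $\omega\rr^{-\gamma}$ are both at most $Cw^p\eta$, so this term corrects the second failure. Its cutoff error is at most $Cw^p\omega$. That error is supported where $b=\omega$ or where $r\le3R$, so it is $o(b)$ as $w\to0$.

A fixed multiple of the sum of the three terms therefore satisfies the hypotheses of Lemma \ref{perturb}, and we obtain $\Sigma'$. By (M1) and the estimate for $u$, the graphs of $\tau u$, $0\le\tau\le1$, are embedded in the cone over $\NN$ outside a fixed ball. They converge to $\Sigma$ on compact sets as $R\to\infty$ and $w\to0$. Lemma \ref{lift} gives the remaining assertions.
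\end{proof}

\section{Producing expanders in a prescribed isotopy class}

Let $X^n\subset\R^N$ be asymptotically conical with embedded link $\Gamma$. A \textbf{$k$-handle} is an embedding $\hh:D^k\times D^m\to S^{N-1}$, with $m=n-k\ge1$, which meets $\Gamma$ exactly in $\partial D^k\times D^m$. To form $X\cup\hh$, truncate $X$ at a large radius, glue on the correspondingly dilated handle, continue outwards by the cone over the new boundary, and round the corners. The result depends only on the isotopy class of the pair $(X,\hh)$. Making the handle thinner does not change it.

By embedded Morse theory \cite{Rourke}, passing a nondegenerate critical point of $r$ of index $k<n$ amounts to attaching a $k$-handle. On a level just below the critical one, this handle is the small disc spanning the descending sphere, thickened in the ascending directions. The isotopies constructed below are all uniformly conical outside a large ball, so they restrict to isotopies of truncations.

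\begin{thm}[Attaching a handle at infinity]\label{attach}
Let $\Sigma$ be admissible, possibly empty, with link $\Gamma\subset\NN$. Let $\hh$ be a $k$-handle contained in $\NN$, $0\le k\le n-1$. Then there is an admissible $\Sigma'$ such that $\hat\Sigma'$ is isotopic to $\hat\Sigma\cup\hh$. The isotopy goes through graphs over immersed hypersurfaces of $\R^{n+1}$, and it can be made arbitrarily close to the identity on any given ball.
\end{thm}

\begin{proof}
Extend $\hh$ to a chart $\mathcal O=\{|s|<2,\ |y|<1\}\subset\NN$ with $\Gamma\cap\mathcal O=\{|s|=1\}$. After an isotopy supported near its center, we may assume that near $0$ the coordinates $(s,y)$ are those of Proposition \ref{handle}, for a suitable orthonormal basis of $\R^{n+1}$. Take $\lambda$ from that proposition, so small that this holds on $\{|s|\le2\lambda,\ |y|\le\lambda\}$. If $k=0$, go directly to the last two paragraphs.

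\emph{Shrinking the handle by local moves.} Consider the domains $G_b=\{|s|\ge b(s/|s|,y)\}\subset\mathcal O$, where $0<b\le1$ and $b=1$ near $|y|=1$. The boundary of each carries an obvious handle $\{|s|\le b,\ |y|\le\delta\}$. Let $b_*$ be such a function with $b_*=\lambda$ for small $y$. Subdivide the segment from $1$ to $b_*$ and use a partition of unity. This gives
\[
1=b_0\ge b_1\ge\dots\ge b_I=b_*,
\]
where each difference $b_i-b_{i+1}$ is $C^1$-small and has small support.

Near that support, use coordinates $(\vartheta,\zeta)$ as in Proposition \ref{finger}, with the vertical direction normal to $\partial G_{b_i}$ at some point. Then locally
\[
G_{b_i}=\{\zeta\le f\},\qquad G_{b_{i+1}}=\{\zeta\le f+a\},
\]
with $a\ge0$ of compact support. Extend $f$ smoothly to $S^{n-1}$. Interpolating linearly in $\zeta$ at each stage gives an increasing path $G^\tau$, $0\le\tau\le I$, of domains of the form $G_b$. Sliding vertically moves their boundaries, and we extend this motion to a compactly supported isotopy $\Psi_\tau$ of $\mathcal O$.

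Let $\hh_I$ be the obvious handle of $G^I$, and put $\hh_\tau=\Psi_\tau\Psi_I^{-1}\hh_I$. Let $S_\tau\subset\partial G^\tau$ be the attaching sphere of its core. Then $\hh_0$ is isotopic to $\hh$ through handles on $\Gamma$, namely the images under $\Psi_\tau^{-1}$ of the obvious handles of $G^\tau$.

\emph{Following the moves with fingers.} We construct admissible expanders $\Sigma_i$, $0\le i\le I$, starting from $\Sigma_0=\Sigma$, whose links $\Gamma_i$ satisfy:
\begin{enumerate}
\item[(a)] $\Gamma_i\cap\mathcal O\subset G^i$, and $\Gamma_i$ agrees with $\partial G^i$ near $S_i$;
\item[(b)] $(\hat\Sigma_i,\hh_i)$ is isotopic to $(\hat\Sigma,\hh_0)$, once the handles are made thin enough.
\end{enumerate}

Given $\Sigma_i$, let $Z$ be the set of $\vartheta$ in the support of $a$ whose point on the graph of $f$ belongs to $S_i$. The sphere $S_i$ has trivial normal bundle of rank $m\ge1$ in $\partial G^i$. So $Z$ lies in a hypersurface of $S^{n-1}$, and Proposition \ref{finger} applies. By (a), the set $K^*$ meets $\Gamma_i$ only along $S_i$. Hence \eqref{match} holds for a thin neighborhood $U$ of $K^*$ which meets vertical lines in intervals. Let $\Sigma_{i+1}$ be given by Proposition \ref{graft}.

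Over $U$, the glued hypersurface $Y$ and the end of $\Sigma_i$ are both vertical graphs. Linear interpolation between them is an isotopy, and it lifts by Lemma \ref{lift}. In $U$ its links are the graphs of $f+\tau a\chi_w$, $0\le\tau\le1$. These links lie in $G^{i+\tau}$ and agree with $\partial G^{i+\tau}$ near $S_{i+\tau}$. The handle $\hh_{i+\tau}$ lies outside $G^{i+\tau}$ apart from its attaching region, so it is a handle on them. This proves (a) and (b) for $i+1$.

\emph{Inserting the handle.} The core of $\hh_I$ is the cap $K$ of Proposition \ref{handle}, and near $K$ the link is $\{|s|=\lambda\}$. So \eqref{match} holds for a thin neighborhood of $K$. Graft in the round handle by Proposition \ref{graft}.

The hypersurface $Y\cap B_{3R}$ is a small perturbation of $\Sigma_I\cap B_{3R}$. Outside this ball, $r$ has exactly one critical point on $Y$, and it is nondegenerate of index $k$. By Proposition \ref{handle}(2), on each level between $3R$ and the critical level, the cap $\{y=0,\ |s|\le\sigma(r)\}$, thickened in the $y$-directions, is a handle on that level. Just below the critical level it is the handle given by Morse theory. At $r=3R$ it is a small perturbation of $\hh_I$. Hence $\hat Y$ is isotopic to $\hat\Sigma_I\cup\hh_I$, and so to $\hat\Sigma\cup\hh$. Each of the finitely many steps can be made as small as we like on a given ball.
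\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{main1}]
We may assume that $0\notin X$, and that $r$ is Morse on $X$ with distinct critical values and no critical point of index $n$. Choose regular values $a_0<a_1<\cdots$, with $a_0$ below the first critical value and exactly one critical value between consecutive ones.

We construct admissible expanders $\Sigma_j$ with $q=0$, radii $R_j\ge j$ beyond which $\Sigma_j$ is transverse to all spheres, and orientation-preserving diffeomorphisms
\[
\phi_j:(B_{a_j},X\cap B_{a_j})\to(B_{R_j},\Sigma_j\cap B_{R_j}).
\]
Start with $\Sigma_0=\emptyset$. Given $\phi_j$, carry the next handle of $X$ to the link of $\Sigma_j$ and apply Theorem \ref{attach} with $\NN=S^n$. This gives $\Sigma_{j+1}$ and $\phi_{j+1}$, with $\phi_{j+1}$ as close as we like to $\phi_j$ on $B_{a_j}$.

If there are finitely many critical points, $X$ is a product beyond the last one and we are done. Otherwise we make the approximations so close that the $\phi_j$ converge smoothly on compact sets to an injective local diffeomorphism $\phi$ with $\phi(B_{a_j})\supset B_{R_j-1}$. Then $\phi$ is an orientation-preserving diffeomorphism of $\R^{n+1}$, and hence is isotopic to the identity. The hypersurface $\phi(X)$ is a locally smooth limit of the $\Sigma_j$, so it is a stable expander.
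\end{proof}

For higher codimension we need the following result, in its $C^0$-small and relative form. Here a family of vector fields is called normal if it is independent modulo the tangent space.

\begin{thm}[Multi-compression theorem, Rourke--Sanderson {\cite[\S4]{RS}}]\label{compress}
Let a compact $k$-manifold be embedded in $\mathcal Q^n\times\R^q$, $k<n$, with $q$ independent normal vector fields. Then a $C^0$-small isotopy of the manifold and the fields makes the fields parallel to the coordinate directions of $\R^q$. If they are already parallel near the boundary, the isotopy can be taken to be fixed near the boundary.
\end{thm}

\begin{proof}[Proof of existence in Theorem \ref{main2}]
Put $q=N-n-1$. Let $\xi$ be a normal $q$-frame on $X$, and write $X=\hh_1\cup\dots\cup\hh_I$ with handles of index less than $n$. The case $q=0$ is immediate from Theorem \ref{attach}, so let $q\ge1$.

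\emph{An immersed hypersurface with heights.} We show by induction that $X_j=\hh_1\cup\dots\cup\hh_j$ is isotopic to $\hat\Sigma_j$ for an admissible $\Sigma_j$. We also require that the isotopy take $\xi$ to a frame homotopic to the vertical one, by which we mean the coordinate frame of $\R^q$.

Assume this for $j$, and carry $\hh=\hh_{j+1}$ to the link of $\hat\Sigma_j$. Trivialize the normal bundle of $\hh$ in the sphere by a $q$-frame $\xi'$. The handle is contractible and the space of $q$-frames in $\R^{q+1}$ is connected. So we may assume that $\xi=\xi'$ on $\hh$.

Now deform $\xi$ on $\hat\Sigma_j$ to the vertical frame. Along the link, this homotopy is induced by a path of automorphisms of the normal bundle starting at the identity. It is therefore induced by an isotopy of the sphere which fixes the link pointwise. Apply this isotopy to $(\hh,\xi')$. Afterwards $\xi$ is vertical on $\hat\Sigma_j$ and near the attaching region, and it is normal to $\hh$ in the sphere.

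By general position the core of $\hh$ misses the $(q-1)$-sphere $S^{N-1}\cap(\{0\}\times\R^q)$, so it lies in $S^n\times\R^q$. Theorem \ref{compress} makes $\xi'$ vertical along the core. The isotopy is $C^0$-small and fixed near the boundary, so the interior of the core stays off the link. After thinning, $\hh$ is transverse to the vertical directions. Together with a thin collar of the link, it lies in a sheet. Theorem \ref{attach} now gives $\Sigma_{j+1}$. Its isotopy goes through graphs, so it preserves the vertical frame. This completes the induction.

\emph{An expander in $\R^N$.} Let $\Sigma=\Sigma_I$ have link $\Gamma$. Let $\Gamma_\eps\subset S^{N-1}$ be the radial projection of $(\iota,\eps v)(\Gamma)$. As $\eps\to0$ these links converge smoothly to the immersion $\Gamma$. Let $Y_\eps$ equal $\Sigma\times\{0\}$ for $r\le R$ and $\Gamma_\eps[20]$ for $r\ge2R$, and interpolate in between.

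Apply Lemma \ref{perturb} with $p=\gamma=1$ and $\omega=\rr^{-4}$. For $B$ take a multiple of the function $B_4$ of \eqref{oldbarrier}, continued as a multiple of $r^{-4}$. The curvature of $Y_\eps$ is $O(1/r)$ uniformly, so the hypotheses on $B$ hold. By Corollary \ref{expansion}, the error is as small as required for $R$ large and then $\eps$ small. We obtain strictly stable asymptotically conical expanders $\Sigma_\eps$ with links $\Gamma_\eps$. As $R\to\infty$ and $\eps\to0$, they converge to $\Sigma\times\{0\}$ on compact sets.

Write $(x,V_\eps)\in\R^{n+1}\times\R^q$ for the position on $\Sigma_\eps$. Like every coordinate function on an expander, $V_\eps$ satisfies $\LL V_\eps=V_\eps/2$. Also $V_\eps/\eps-V=o(r)$. The proof of \eqref{height} applies on $\Sigma_\eps$, and gives $|V_\eps/\eps-V|\le C/\rr$ uniformly. Hence $V_\eps/\eps\to v_\Sigma$ on compact sets.

The projection of $\Sigma_\eps$ to $\R^{n+1}$ is a $C^1$-small normal graph over $\Sigma$. So Lemma \ref{lift} shows that $(x,V_\eps/\eps)$ is an embedding isotopic to $\hat\Sigma$. Rescaling the $\R^q$ factor, $\Sigma_\eps$ is embedded and its truncation is isotopic to $X$.
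\end{proof}

\section{Radial openness of expanders and some examples}

The converse direction is the computation in \cite[\S4]{MrW}, which works in every dimension and codimension.

\begin{proof}[Proof of necessity in Theorems \ref{main1} and \ref{main2}]
For almost every $a\in\R^N$, the function $|x-a|^2$ is Morse on the expander $\Sigma$. If $|a|\le1$, then
\[
\Delta|x-a|^2=2n+|x^\perp|^2-\langle a,x^\perp\rangle\ge2n-\tfrac14>0,
\]
so it has no local maxima. Translating by $-a$ is an isotopy of $\Sigma$. If $\Sigma$ is asymptotically conical, it also induces an isotopy of the truncation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
(1) A connected open manifold $W$ has a proper Morse function $f\ge1$ without local maxima. The radial graph $\{f(\theta)\theta:\theta\in W\}$ is a properly embedded hypersurface on which $r=f$, so Theorem \ref{main1} applies. The Whitehead manifold is an open subset of $S^3$. By \cite{DF}, uncountably many exotic $\R^4$'s are open subsets of $S^4$.

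(2) Choose an embedding $\theta:W\to S^{2n}$. Choose a Morse function $f:W\to[\frac12,1]$ without interior local maxima which has $f^{-1}(1)=\partial W$ as a regular level. Then $f\theta$ is a neat, radially open embedding in $B^{2n+1}$. Its normal bundle is stably trivial of rank $n+1$, hence trivial, so Theorem \ref{main2} applies. Milnor's $E_8$ plumbing of dimension $8$ is parallelizable and is bounded by an exotic sphere.

(3) A knot is ribbon exactly when it bounds a disc in $B^4$ on which $r^2$ is Morse without local maxima. The normal bundle of a disc is trivial, so this is a case of Theorem \ref{main2}.
\end{proof}

\begin{rem}
The hypothesis on the normal bundle in Theorem \ref{main2} is used only to project the handles to immersions in $S^n$. We do not know whether it can be dropped. Likewise, the heights are scaled down only after the last handle has been attached, so our argument does not treat infinite topology in higher codimension. The obstruction above holds with neither restriction, and we expect it to be the only one in general.
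\end{rem}

\end{document}
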